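\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thrm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title[Extraction and completion of Riesz bases]{Extraction and completion of exponential Riesz bases on several intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

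\begin{abstract}
Let $E$ be a finite union of intervals. We prove that every exponential frame on a neighborhood of $E$ contains a Riesz basis in $L^2(E)$, and that every exponential Riesz sequence on a compact subset of the interior of $E$ is contained in such a basis. All frequencies are real. This extends Seip's theorems of 1995 from one interval to any number of intervals. We also show that the assumption on the frame cannot be replaced by a density condition.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Frames and Riesz sequences}
For $\La\subset\R$ put $\E(\La)=\{e^{i\la t}\}_{\la\in\La}$. Given a bounded set $S\subset\R$, suppose that the operator
\[
\ell^2(\La)\to L^2(S),\qquad c\mapsto\sum_{\la\in\La}c_\la e^{i\la t},
\]
is bounded. The system $\E(\La)$ is a \emph{frame} if this operator is onto, a \emph{Riesz sequence} if it is bounded below, and a \emph{Riesz basis} if both hold. Can a frame be reduced to a Riesz basis by deleting exponentials? Can a Riesz sequence be completed to a Riesz basis by adding them?

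For an interval both questions were answered by K.~Seip \cite{Seip} in 1995. A frame on a slightly longer interval always contains a Riesz basis, and a Riesz sequence on a slightly shorter interval is always contained in one. He also showed that both statements fail if the interval is left unchanged.

\medskip

For several intervals the work has concentrated on constructing a single basis. After the partial results of Seip \cite{Seip2}, Yu.~Lyubarskii and Seip \cite{LS}, and N.~Lev \cite{Lev}, G.~Kozma and S.~Nitzan \cite{KN} proved that $\E(\Z)$ contains a Riesz basis for every finite union of subintervals of $[0,2\pi]$. In the other direction, A.~Caragea and D.\,G.~Lee \cite{CL} posed the problem of complementing a given basis to a basis on a larger set, and solved it for $\E(\Z)$ and finite unions of intervals. Further unions of bases taken from lattices were recently obtained by Lee and D.~Walnut \cite{LW}. Some restriction on the set is needed, since Kozma, Nitzan and A.~Olevskii \cite{KNO} found a bounded set with no exponential Riesz basis.

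\medskip

The arguments of \cite{KN,CL,LW} depend on the splitting of a lattice into cosets. Seip's argument depends on the description of frames on an interval by density, which is not available for disconnected sets. As far as we know, the two questions have remained open for general $\La$ even on two intervals of equal length. We answer both for all finite unions of intervals, see Theorems \ref{t:ext} and \ref{t:com}.

\subsection{Vector Paley--Wiener spaces}
Let $PW_\sigma$ be the space of entire functions of exponential type at most $\sigma$ that belong to $L^2(\R)$; thus $PW_0=\{0\}$. For $\tau=(\tau_1,\dots,\tau_n)$, $\tau_j\ge0$, let $PW_\tau$ be the space of columns $F=(F_j)$ with $F_j\in PW_{\tau_j}$. We write $\tau+\sigma$ for $(\tau_1+\sigma,\dots,\tau_n+\sigma)$.

If $E$ is the disjoint union of the intervals $[c_j-\tau_j,c_j+\tau_j]$, then the functions in $L^2(\R)$ with spectrum in $E$ are $f=\sum_je^{ic_jz}F_j$, $F\in PW_\tau$, and
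\begin{equation}\label{e:rows}
f(\la)=v_\la F(\la),\qquad v_\la=(e^{ic_1\la},\dots,e^{ic_n\la}).
\end{equation}
We will allow arbitrary rows $v_\la$, and also matrix weights. The mean of $W$ over an interval $J$ is denoted by $W_J$.

\begin{definition}
A function $W$ from $\R$ to the positive definite $n\times n$ matrices is an \emph{admissible weight} if, for some $C$,
\[
W(x)\le e^{C|x-y|}W(y)\quad(x,y\in\R),\qquad \sup_J\tr\big(W_J(W^{-1})_J\big)\le C.
\]
Put $|u|_x=|W(x)^{1/2}u|$ and $|u|_J=|W_J^{1/2}u|$. The space $PW_\sigma(W)$ consists of the entire $\C^n$-valued functions of exponential type at most $\sigma$ with $\|F\|^2=\int_\R|F(x)|_x^2\,dx<\infty$.
\end{definition}

The second condition on $W$ is the matrix Muckenhoupt condition $(A_2)$.

\begin{definition}
A \emph{system} $(\La,v)$ is a separated set $\La\subset\R$ together with rows $v_\la$ such that $|v_\la u|\le C|u|_\la$ for $u\in\C^n$, $\la\in\La$. (For $PW_\tau$ the weight is $W=I$.) The system is \emph{sampling} for one of our spaces if the map $F\mapsto(v_\la F(\la))\in\ell^2(\La)$ is bounded below, and \emph{complete interpolating} if this map is bijective.
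\end{definition}

For the rows \eqref{e:rows} these properties mean that $\E(\La)$ is a frame and a Riesz basis in $L^2(E)$, respectively.

\subsection{Main results}
In what follows $E$ is a finite union of disjoint nondegenerate compact intervals.

\begin{thrm}\label{t:ext}
Let $\La\subset\R$, and let $\E(\La)$ be a frame in $L^2(E+[-\e,\e])$ for some $\e>0$. Then $\E(\Ga)$ is a Riesz basis in $L^2(E)$ for some $\Ga\subset\La$.
\end{thrm}

\begin{thrm}\label{t:com}
Let $\La\subset\R$, and let $\E(\La)$ be a Riesz sequence in $L^2(K)$, where $K$ is a compact subset of the interior of $E$. Then $\E(\Ga)$ is a Riesz basis in $L^2(E)$ for some $\Ga$ with $\La\subset\Ga\subset\R$.
\end{thrm}

By Seip's examples, one cannot take $\e=0$ or $K=E$. For one interval the assumption of Theorem \ref{t:ext} amounts to having a frame of density above the critical one. For two intervals this weaker assumption is insufficient, however large the density is, see Proposition \ref{p:ex}.

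Theorem \ref{t:com} shows that every exponential Riesz basis in $L^2(K)$ extends to one in $L^2(E)$. The problem in \cite{CL} also asks that the added exponentials form a basis on $E\setminus K$; we do not address that requirement.

Since $K+[-\e,\e]$ is a finite union of intervals for every compact $K$, Theorem \ref{t:ext} has a consequence for arbitrary spectra.

\begin{cor}
Let $K\subset\R$ be compact and let $\La\subset\R$ be separated. The system $\E(\La)$ is a frame on some neighborhood of $K$ if and only if it contains a Riesz basis in $L^2(K+[-\e,\e])$ for some $\e>0$.
\end{cor}

Both theorems follow from a statement about multichannel sampling.

\begin{thrm}\label{t:vec}
A system that is sampling for $PW_{\tau+\e}$, $\e>0$, contains a complete interpolating system for $PW_\tau$.
\end{thrm}

We prove it by induction on the number of components. Each step produces a matrix weight and uses the following result.

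\begin{thrm}\label{t:w}
Let $W$ be admissible and $0<\sigma<\sigma'$. A system that is sampling for $PW_{\sigma'}(W)$ contains a complete interpolating system for $PW_\sigma(W)$.
\end{thrm}

To prove Theorem \ref{t:w} we find, in most places on the line, large finite sets $\Ga\subset\La$ for which the conditions $v_\ga F(\ga)=0$, seen from a distance, are close to divisibility of $F$ by a \emph{scalar} polynomial. A random choice achieves this up to a bounded matrix factor. That factor is then cancelled by a bounded number of further points of $\La$. The proof does not use \cite{KN}. It relies on compactness and gives no explicit Riesz bounds.

\subsection*{Organization of the paper and notations}
Section 2 collects the auxiliary lemmas. Theorem \ref{t:w} is proved in Section 3, and Theorems \ref{t:vec}, \ref{t:ext} and \ref{t:com} in Section 4. Section 5 contains examples.

We write $A\lesssim B$ if $A\le CB$ with $C$ independent of the variables in question, and $A\asymp B$ if $A\lesssim B\lesssim A$. For matrices these are inequalities of quadratic forms. We say that $\Ga$ \emph{annihilates} a vector or matrix function $\Phi$ if $v_\ga\Phi(\ga)=0$ for all $\ga\in\Ga$. For a polynomial $P$ of degree $m$ we put $P^{[L]}(z)=L^{-m}P(Lz)$.

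\section{Preliminary results}

If $W$ is admissible, then so is $W^{-1}$. For $J'\subset J$, the $(A_2)$ condition gives
\begin{equation}\label{e:doub}
\frac{|J'|}{|J|}W_{J'}\le W_J\lesssim\frac{|J|}{|J'|}W_{J'},\qquad\text{and hence}\qquad W(x)\lesssim(1+|x-y|)^2W(y).
\end{equation}
By Chebyshev's inequality, for every $K>1$,
\begin{equation}\label{e:cheb}
K^{-1}W_J\le W(x)\le KW_J\quad\text{on $J$, outside a set of measure}\ \lesssim|J|/K.
\end{equation}
If $F\in PW_\sigma(W)$, then $(F(z)-F(0))/z\in L^2(\R)$ by \eqref{e:doub}. So $|F(z)|\lesssim(1+|z|)e^{\sigma|\Im z|}$, and $F$ is reproduced by convolution with a band-limited Schwartz function. Together with \eqref{e:doub}, this yields the Plancherel--P\'olya inequality
\begin{equation}\label{e:PP}
\sum_{k\in\Z}\ \sup_{|z-k|\le R}|F(z)|_k^2\le C_R\|F\|^2.
\end{equation}

We use two results on matrix weights. By the theorem of Treil and Volberg \cite{TV}, the Hilbert transform $Hf(x)=\mathrm{p.v.}\int f(t)(x-t)^{-1}dt$ is bounded in $L^2(W)$ if and only if $W$ satisfies $(A_2)$. By the theorem of Christ and Goldberg \cite{CG}, under this condition the operator
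\[
\mathcal M_Wa(x)=\sup_{J\ni x}\frac1{|J|}\int_J\|W(x)^{1/2}W(t)^{-1/2}\|\,|a(t)|\,dt
\]
is bounded in $L^2(\R)$. Applying the first theorem to $W^{-1}$ and $f=1_{[0,1]}u$, we get $\int\|W(x)^{-1}\|(1+x^2)^{-1}dx<\infty$. Thus $f/(1+|x|)$ is integrable for $f\in L^2(W)$, and $L^2(W)$ contains no nonzero polynomials.

The first lemma is a standard construction of sine-type functions.

\begin{lem}\label{l:sine}
Let $Z$ be a real sequence, possibly with repetitions, and let $\nu$ be its counting function, with any additive constant. Suppose that $h(x)=\nu(x)-\sigma x/\pi$ and $\int_0^xh$ are bounded. Then there is an entire function $q$ with
\[
|q(z)|\asymp e^{\sigma|\Im z|}\prod_{t\in Z}\min(1,|z-t|).
\]
\end{lem}

\begin{proof}
Put $q(z)=\lim_{R\to\infty}\prod_{|t|<R}(1-z/t)$, with the factor $z$ for $t=0$. If $|\Im z|\ge1$, then
\[
\log\Big|\frac{q(z)}{q(i)}\Big|-\sigma(|\Im z|-1)=\int_\R\log\Big|\frac{z-t}{i-t}\Big|\,dh(t),
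\]
which is bounded after two integrations by parts. For $z=x+iy$, $|y|<1$, compare $q(z)$ with $q(x+i)$. A zero with $|z-t|\ge1$ contributes $O((1+|x-t|)^{-2})$ to $\log|q(z)/q(x+i)|$, and the number of other zeros is bounded.
\end{proof}

Fix $\alpha\in(0,1/8)$. For an interval $J$, let $\Delta_J$ be the closed concentric disc of radius $(\frac12-\alpha)|J|$, and put $\|\varphi\|_J^2=\int_{\partial\Delta_J}|\varphi(z)|_J^2\,|dz|$.

\begin{lem}\label{l:cauchy}
Let $J_k$ be intervals with disjoint interiors. Let $r_k$ be $\C^n$-valued rational functions that vanish at infinity and have all poles inside $\Delta_{J_k}$, only finitely many of them nonzero. Then
\begin{equation}\label{e:C0}
\sum_k\Big\|\sum_{j\ne k}r_j\Big\|_{J_k}^2\le C_0^2\sum_k\|r_k\|_{J_k}^2,
\end{equation}
where $C_0$ depends only on $W$ and $\alpha$. If $1\le|J_k|\le N$ for all $k$, then also
\begin{equation}\label{e:CN}
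\int_\R\Big|\sum_kr_k(x+iN)\Big|_x^2dx\le C_N\sum_k\|r_k\|_{J_k}^2.
\end{equation}
\end{lem}

\begin{proof}
Put $L_j=|J_j|$. Write each $r_j$ as a Cauchy integral over $\partial\Delta_{J_j}$, using the same angular parameter on all circles. By Minkowski's inequality it suffices to treat $r_j=L_ja_j/(z-\zeta_j)$, $\zeta_j\in\partial\Delta_{J_j}$, with $\sum L_j|a_j|_{J_j}^2$ on the right-hand side.

By \eqref{e:cheb}, the middle half of $J_j$ contains a set $G_j$ with $|G_j|\ge L_j/4$ on which $W\asymp W_{J_j}$. Put $f=\sum_jL_j|G_j|^{-1}a_j1_{G_j}$, so that $\|f\|^2_{L^2(W)}\asymp\sum L_j|a_j|_{J_j}^2$. If $j\ne k$, $z\in\Delta_{J_k}$, $x\in G_k$ and $t\in G_j$, then $|z-\zeta_j|\asymp|x-t|\gtrsim L_j+L_k$. Therefore
\[
\Big|\sum_{j\ne k}r_j(z)\Big|_{J_k}\lesssim|Hf(x)|_x+|H(f1_{J_k})(x)|_x+\sum_{j\ne k}\int_{G_j}\frac{L_k+L_j}{(x-t)^2}|f(t)|_x\,dt.
\]
Square this, integrate over $x\in G_k$, and sum over $k$. The first two terms are controlled by the boundedness of $H$. The part of the last term that contains $L_k$ is dominated by $\mathcal M_Wa(x)$, where $a(t)=|f(t)|_t$. The part that contains $L_j$ is dominated by a positive integral operator applied to $a$, whose adjoint is dominated by $\mathcal M_{W^{-1}}$. This proves \eqref{e:C0}.

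For $x\notin J_j$ and $t\in G_j$, the difference of $(x+iN-\zeta_j)^{-1}$ and $(x-t)^{-1}$ is $O_N((1+|x-t|)^{-2})$. So the same argument gives \eqref{e:CN}, the term with $x\in J_j$ being estimated directly.
\end{proof}

\begin{definition}
A set $\Ga\subset\R$ of $nm$ points with nonzero rows $v_\ga$ is \emph{balanced of degree $m$} if it annihilates no nonzero $\C^n$-valued polynomial of degree less than $m$. In this case it annihilates a unique monic $n\times n$ matrix polynomial $P_\Ga$ of degree $m$. We put $P_\varnothing=I$.
\end{definition}

The next lemma lists elementary facts about matrix polynomials, cf.\ \cite{GLR}.

\begin{lem}\label{l:bal}
Let a set $\Ga$ of $nm$ points with nonzero rows annihilate a monic matrix polynomial $P$ of degree $m$.
\begin{enumerate}
\item[(a)] The set $\Ga$ is balanced, and $\det P=\prod_{\ga\in\Ga}(z-\ga)$. Let $\Phi$ be holomorphic on a closed disc with $\Ga$ in its interior. Then $\Ga$ annihilates $\Phi$ if and only if $P^{-1}\Phi$ is holomorphic, and if and only if $\oint z^kP^{-1}\Phi\,dz=0$ for $0\le k<m$.
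\item[(b)] Let $\Ga'$ be disjoint from $\Ga$. Then $\Ga\cup\Ga'$ is balanced if and only if $\Ga'$ is balanced for the rows $v_\ga P(\ga)$. If $P'$ is the polynomial of the latter set, then $P_{\Ga\cup\Ga'}=PP'$.
\item[(c)] We have $P=(z-A_1)\cdots(z-A_m)$, where each $A_s$ has eigenvalues in $\Ga$ and a basis of left eigenvectors of the form $v_\ga P_{\Ga_0}(\ga)$, with $\Ga_0\subset\Ga$ balanced and $\ga\in\Ga\setminus\Ga_0$.
\end{enumerate}
\end{lem}

\begin{proof}
The determinant is monic of degree $nm$ and vanishes on $\Ga$. Its zeros are therefore simple, and the residue of $P^{-1}$ at $\ga$ is a nonzero column times $v_\ga$. This gives the first equivalence in (a), and shows that a nonzero annihilated polynomial has degree at least $m$. The sum of the principal parts of $P^{-1}\Phi$ is $P^{-1}p$ for some polynomial $p$. It is $O(z^{-m-1})$ only if $p=0$, which gives the second equivalence.

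Part (b) follows from (a). For (c), note that the rows of $\Ga$ span $\C^n$ if $m\ge1$. Any $n$ points with independent rows form a balanced set with polynomial $z-A_1$, where $v_\ga A_1=\ga v_\ga$. Now apply (b) and continue.
\end{proof}

The last lemma is a form of the known second moment bound for volume sampling, see \cite{DW}.

\begin{lem}\label{l:vol}
Let $X$ be a $d$-dimensional subspace of $\ell^2(Y)$, where $Y$ is finite. There is a random $d$-element set $\Ga\subset Y$ such that every $b\in\ell^2(Y)$ agrees on $\Ga$ with a unique $I_\Ga b\in X$, and $\mathbb E|\psi(I_\Ga b)|^2\le\|\psi\|^2\|b\|^2$ for all $b$ and all $\psi\in X^*$.
\end{lem}

\begin{proof}
Let the columns of $A$ be an orthonormal basis of $X$, and choose $\Ga$ with probability $|\det A_\Ga|^2$. This law does not depend on the basis, so we may assume that $\psi$ is the first coordinate. By Cramer's rule, $\psi(I_\Ga b)\det A_\Ga=\det A'_\Ga$, where $A'$ is $A$ with its first column replaced by $b$. By the Cauchy--Binet formula, $\sum_\Ga|\det A'_\Ga|^2=\det(A'^*A')\le\|b\|^2$.
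\end{proof}

\section{Components of equal type}

\subsection{Good intervals}
Let $(\La,v)$ and $W$ be as in Theorem \ref{t:w}. Fix $\sigma_1\in(\sigma,\sigma')$, then $\alpha\in(0,1/8)$ and $\rho$, and finally $\eta\in(0,1/2)$, so that
\[
\sigma<\pi\rho<(1-8\alpha)\sigma_1,\qquad 3\eta C_0<1.
\]

\begin{definition}
An interval $J=[x,x+L]$, $L\in\N$, is \emph{good} if there are a balanced set $\Ga\subset\La$ of degree $m>\rho L$ and a monic scalar polynomial $q$ of degree $m$ such that $\Ga$ and the zeros of $q$ lie in $(x+2\alpha L,\,x+(1-2\alpha)L)$, and
\begin{equation}\label{e:good}
\big\|W_J^{1/2}(P_\Ga/q-I)W_J^{-1/2}\big\|<\eta\quad\text{on }\partial\Delta_J.
\end{equation}
It is \emph{$N$-good} if, in addition, $L\le N$ and
\begin{equation}\label{e:Ngood}
\|p/q\|_J^2<N\sum_{\ga\in\Ga}|v_\ga p(\ga)|^2
\end{equation}
for all nonzero $\C^n$-valued polynomials $p$ of degree less than $m$.
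\end{definition}

A good interval is $N$-good for all large $N$.

\begin{prop}\label{p:good}
For every $\beta>0$ there is $N$ such that, in each interval of length $T\ge N$, all points outside a set of measure less than $\beta T$ are left endpoints of $N$-good intervals.
\end{prop}

We work with weak limits of translates, in the manner of Beurling. Let $B_x$ be the upper triangular matrix with positive diagonal for which $B_x^*W(x)B_x=I$. After a change of basis, $W(0)=I$. For $\omega=(\La,v,W)$ put
\[
\theta_x\omega=\big(\La-x,\ (v_\la B_x),\ B_x^*W(\cdot+x)B_x\big).
\]
We say that triples converge if the sets converge locally, the rows converge at corresponding points, and the weights converge locally uniformly. Let $\Omega$ be the closure of the orbit of the given triple. It is compact and metrizable, and $\theta_x$ is a continuous flow on it. All elements of $\Omega$ are systems with admissible weights, with common constants. By \eqref{e:doub}, they also satisfy the sampling inequality for Schwartz functions of type at most $\sigma'$.

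The set $U_N$ of those $\omega$ for which some interval $[0,L]$ is $N$-good is open and increases with $N$. Moreover, $\theta_x\omega\in U_N$ exactly when $x$ is the left endpoint of an $N$-good interval for $\omega$. Suppose that Proposition \ref{p:good} fails, and average the orbit over an offending interval for each $N$. A weak limit of these averages is an invariant probability measure that gives mass at least $\beta$ to every closed set $\Omega\setminus U_N$, and hence to their intersection. By the ergodic decomposition, it remains to prove the following:
\begin{equation}\label{e:claim}
\text{if $\mu$ is ergodic, then $\mu$-almost every $\omega$ has a good interval $[0,L]$.}
\end{equation}

\subsection{Clusters and their directions}
A \emph{cluster} of $\omega$ is a pair $(\Ga,\la)$, where $\Ga\subset\La$ is balanced, $\la\in\La\setminus\Ga$ and $v_\la\ne0$. Its \emph{directions} are the nonzero complex multiples of the row $v_\la P_\Ga(\la)$. Let $\V=\V(\omega)$ be the closure of the set of directions of all clusters. Note that $\V(\theta_x\omega)=\V(\omega)B_x$.

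A cluster has \emph{size less than $R$ at $X$} if its points lie in $(X-R,X+R)$ and the coefficients of $P_\Ga(X+\cdot)$ have norms less than $R$. Clusters $(\Ga_L,\la_L)$ \emph{converge to $(x,w)$} along a sequence $L\to\infty$ if they have a common degree $m$, their sizes at some points $X_L$ are bounded, $X_L/L\to x$, and suitable directions tend to $w\ne0$. In that case
\begin{equation}\label{e:collapse}
P_{\Ga_L}^{[L]}(z)\to(z-x)^mI.
\end{equation}

\begin{lem}\label{l:typ}
Let $\mu$ be ergodic. For almost every $\omega$ there is an infinite set $\mathcal L\subset\N$ with the following properties.
\begin{enumerate}
\item[(a)] $W_{[0,L]}\asymp I$ for $L\in\mathcal L$.
\item[(b)] Let $x\in(0,1)$, $w\in\V\setminus\{0\}$ and $\delta>0$. Every infinite subset of $\mathcal L$ contains a sequence along which some clusters converge to a pair $(x',w')$ with $|x-x'|+|w-w'|<\delta$.
\end{enumerate}
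\end{lem}

\begin{proof}
Put $f_L(\omega)=\tr W_{[0,L]}+\tr\big((W_{[0,L]})^{-1}\big)$. For $x\in[0,L]$ and $J=[0,2L]$, \eqref{e:doub} gives
\[
f_L(\theta_x\omega)\lesssim\tr\big(W(x)^{-1}W_J\big)+\tr\big(W(x)(W_J)^{-1}\big).
\]
The mean of the right-hand side over $[0,L]$ is bounded by $(A_2)$. Hence $\int f_L\,d\mu\lesssim1$, and Fatou's lemma gives (a).

Let $\V_R(\omega)$ consist of $0$ and the directions of the clusters of size less than $R$ at $0$. The function $\dist(w,\V_R(\omega))$ is upper semicontinuous in $\omega$ and Lipschitz in $w$. As $R\to\infty$ it decreases to $\dist(w,\V(\omega))$, uniformly on the unit sphere by Dini's theorem. So, for each $\kappa>0$, the Borel sets
\[
\Omega_{\kappa,R}=\Big\{\omega:\ \sup_{|w|=1}\big(\dist(w,\V_R(\omega))-\dist(w,\V(\omega))\big)<\kappa\Big\}
\]
increase to $\Omega$. By Birkhoff's theorem, for almost every $\omega$ and all rational $\kappa,R$, the set $\{X>0:\theta_X\omega\in\Omega_{\kappa,R}\}$ has density $\mu(\Omega_{\kappa,R})$.

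Take a short interval $Y\subset(0,1)$ around $x$. By (a) and \eqref{e:cheb}, there is $K$ such that $\|B_X^{\pm1}\|\le K$ on at least half of $LY$ for all $L\in\mathcal L$. Choose $\kappa$ small, and then $R$ with $\mu(\Omega_{\kappa,R})>1-|Y|/3$. For all large $L\in\mathcal L$, some $X\in LY$ satisfies both $\|B_X^{\pm1}\|\le K$ and $\theta_X\omega\in\Omega_{\kappa,R}$. Then $\omega$ has a cluster of size less than $K^2R$ at $X$ with a direction within $K^2\kappa|w|$ of $w$. The degrees of these clusters are bounded because $\La$ is separated. Passing to a subsequence gives (b).
\end{proof}

Fix such $\omega$ and $\mathcal L$. All sequences $L\to\infty$ below are taken from $\mathcal L$. The next lemma shows that any direction from $\V$ can be imitated at any place.

\begin{lem}\label{l:merge}
Let $x_1,\dots,x_{nm}\in(0,1)$ be distinct, and let $w_i\in\V\setminus\{0\}$. Let holomorphic matrix functions $g_L$ converge uniformly near the points $x_i$ to an invertible function $g$. Suppose that $Q$ is a monic matrix polynomial of degree $m$ and $w_ig(x_i)Q(x_i)=0$ for all $i$.

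Then for every $\delta>0$, along a subsequence, there are sets $\Ga'_L\subset\La$, balanced for the rows $v_\ga g_L(\ga/L)$, whose polynomials $P'_L$ satisfy $(P'_L)^{[L]}\to b\widetilde Q$. Here $\widetilde Q$ is monic of degree $m$ with coefficients within $\delta$ of those of $Q$, and $b$ is a monic scalar polynomial with real zeros. These zeros and the sets $\Ga'_L/L$ lie within $\delta$ of $\{x_i\}$.
\end{lem}

\begin{proof}
Being balanced is an open condition, and the polynomial depends continuously on the points and rows. So by Lemma \ref{l:typ} there are clusters $(\Ga_{i,L},\la_{i,L})$ of degrees $m_i$ that converge to nearby pairs $(x'_i,w'_i)$, such that the points $x'_i$ with the rows $w'_ig(x'_i)$ are balanced and their polynomial $\widetilde Q$ is close to $Q$. Let $w_{i,L}\to w_i'$ be the directions of these clusters, and let $\Ga'_L$ be the set of all their points. Put $b=\prod(z-x'_i)^{m_i}$ and $d=m+\sum m_i$. Then $\Ga'_L$ has $nd$ points.

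Let $p$ be a vector polynomial and $\Psi_i=(P_{\Ga_{i,L}}^{[L]})^{-1}g_Lp$. By Lemma \ref{l:bal}(a), the conditions $v_\ga(g_Lp)(\ga/L)=0$ at the points of the $i$-th cluster are equivalent to
\[
\oint z^k\Psi_i(z)\,dz=0\quad(0\le k<m_i),\qquad\oint\frac{w_{i,L}\Psi_i(z)}{z-\la_{i,L}/L}\,dz=0,
\]
where the integrals are taken over a fixed small circle around $x'_i$. By \eqref{e:collapse}, these $nd$ linear functionals of $p$ converge. The limiting conditions say that $p=b\tilde p$ and $w'_ig(x'_i)\tilde p(x'_i)=0$ for all $i$. They have no nonzero solution of degree less than $d$, and their monic matrix solution of degree $d$ is $b\widetilde Q$. The lemma follows from the continuity of solutions of a nonsingular linear system.
\end{proof}

Call a matrix \emph{elementary} if it has real eigenvalues and a basis of left eigenvectors in $\V$. Inverses, real multiples and real translates of an elementary matrix are elementary.

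\begin{lem}\label{l:inv}
If $A$ is elementary, then $\V A\subset\V$.
\end{lem}

\begin{proof}
Let $w_1,\dots,w_n\in\V$ be the eigenvectors of $A$. Since $\V$ is a closed cone, we may assume that $A=x-B$, where $w_jB=x_jw_j$ and $x,x_1,\dots,x_n\in(0,1)$ are distinct.

Given $w\in\V\setminus\{0\}$, take clusters $(\Ga_L,\la_L)$ of degree $m$ that converge to a pair $(x',w')$ close to $(x,w)$. Apply Lemma \ref{l:merge} with $Q=z-B$ and $g_L=(z-x')^{-m}P_{\Ga_L}^{[L]}\to I$. By Lemma \ref{l:bal}(b), the pair $(\Ga_L\cup\Ga'_L,\la_L)$ is a cluster with direction $v_{\la_L}P_{\Ga_L}(\la_L)P'_L(\la_L)$. Suitable multiples of these rows tend to $w'\widetilde Q(x')$, which therefore lies in $\V$. This row can be made arbitrarily close to $wQ(x)=wA$.
\end{proof}

\subsection{Proof of Proposition \ref{p:good}}
We verify \eqref{e:claim} for the chosen $\omega$.

\textit{A first approximation}.
Let $s(z)=\sin\sigma_1z$. Let $q_L$ be the monic polynomial whose zeros $t$ are the zeros of $s$ in $L[4\alpha,1-4\alpha]$. Its degree $m$ exceeds $\rho L$ for large $L$. Put $Y_L=\La\cap L[3\alpha,1-3\alpha]$, and let $X_L$ be the space of functions
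\[
F(z)=s(z)\sum_t\frac{a_t}{z-t},\qquad a_t\in\C^n.
\]
We claim that, for large $L$,
\begin{equation}\label{e:local}
\sum_t|a_t|_t^2\lesssim\sum_{\la\in Y_L}|v_\la F(\la)|^2,\qquad F\in X_L.
\end{equation}
Put $J_*=[\frac72\alpha,1-\frac72\alpha]$. Let $\varphi$ be the convolution of $1_{LJ_*}$ with a fixed Schwartz function of integral $1$ and type at most $\sigma'-\sigma_1$. Then $|\varphi|\lesssim1$ on $\R$, $|\varphi(t)|\ge1/2$ at the zeros of $q_L$, and $|\varphi(\la)|\lesssim(L+|\la|)^{-10}$ on $\La\setminus Y_L$. By \eqref{e:PP} and the sampling inequality,
\[
\sum_t|a_t|_t^2\lesssim\|\varphi F\|^2\lesssim\sum_{\la\in\La}|\varphi(\la)|^2|v_\la F(\la)|^2.
\]
By \eqref{e:doub}, $|v_\la F(\la)|^2\lesssim(L+|\la|)^3\sum|a_t|_t^2$. So the terms with $\la\notin Y_L$ can be absorbed in the left-hand side, and \eqref{e:local} follows.

Thus $F\mapsto(v_\la F(\la))$ embeds $X_L$ in $\ell^2(Y_L)$. Let $\Ga$ be the random set from Lemma \ref{l:vol}. Since $X_L=\{sp/q_L:\deg p<m\}$, the function $s/q_L$ has no zeros on $\Ga$, and $\Ga$ is balanced. Let $u$ be a unit vector, and let $F\in X_L$ interpolate $b_\la=s(\la)v_\la u$ on $\Ga$. Then
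\[
\frac{P_\Ga(z)}{q_L(z)}\,u=u-\sum_t\frac{a_t}{z-t}.
\]
By Lemma \ref{l:typ}(a) and $(A_2)$, we have $\|b\|^2\lesssim L$ and $\sum_t\|W(t)^{-1}\|\lesssim L$. Let $z$ lie on the circle with diameter $J_*$. By \eqref{e:local}, each coordinate of $\sum a_t/(Lz-t)$ is a functional of norm $O(L^{-1/2})$ on $X_L\subset\ell^2(Y_L)$. Hence $\mathbb E\|P_\Ga(Lz)/q_L(Lz)\|^2\lesssim1$.

Integrating over this circle, we find balanced sets $\Ga_L\subset Y_L$ for which the functions
\[
g_L=P_{\Ga_L}^{[L]}/q_L^{[L]}
\]
are bounded in the Hardy space of its exterior. Along a subsequence they converge there locally uniformly to a function $g$ with $g(\infty)=I$. By Lemma \ref{l:bal}(a) and Hurwitz's theorem, $g$ is invertible outside the closed disc with diameter $[3\alpha,1-3\alpha]$. In particular, it is invertible on the circle $\mathcal C=\partial\Delta_{[0,1]}$ and on the interval $Y=(2\alpha,3\alpha)$.

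By Lemma \ref{l:bal}(c), $g_L$ is a product of factors $(z-A)/(z-t)$, where $A$ is elementary, and $t$ and the eigenvalues of $A$ lie in $[3\alpha,1-3\alpha]$. Lemma \ref{l:inv} and a passage to the limit give
\begin{equation}\label{e:ginv}
\V g(x)^{-1}\subset\V,\qquad x\in Y.
\end{equation}

\textit{Approximation of $g^{-1}$}.
We show that $g^{-1}$ is a uniform limit on $\mathcal C$ of functions
\begin{equation}\label{e:Q}
\frac{Q(z)}{q_*(z)}=\frac{z-B_1}{z-y_1}\cdots\frac{z-B_l}{z-y_l},
\end{equation}
where $y_k\in Y$, the matrices $B_k$ are elementary, and their $nl$ eigenvalues are distinct points of $Y$.

Consider the closed additive subgroup of $C(\mathcal C)$ generated by the functions
\[
\log\frac{z-x}{z-y}=\int_x^y\frac{du}{z-u},\qquad x,y\in Y.
\]
Taking $y=x+c/k$, multiplying by $k$ and letting $k\to\infty$, we see that it contains $c/(z-x)$ for all $c\in\R$, $x\in Y$. So it contains the closed real span of these functions. By the Hahn--Banach theorem and analyticity in $u$, this span contains $1/(z-u)$ for all $u\in(\alpha,1-\alpha)$. Consequently, if $a,t\in(\alpha,1-\alpha)$, then $(z-t)/(z-a)$ is a uniform limit on $\mathcal C$ of products of fractions $(z-x)/(z-y)$ with $x,y\in Y$.

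It is enough to approximate $g_L^{-1}$ for a fixed $L$. This function is a finite product of factors $I-\Pi+\frac{z-t}{z-a}\Pi$, where $\Pi$ is a coordinate projection of a basis contained in $\V$. By the previous paragraph, each of them is approximated by products of factors
\[
I-\Pi+\frac{z-x}{z-y}\,\Pi=\frac{z-B}{z-y},\qquad B=x\Pi+y(I-\Pi),\quad x,y\in Y.
\]
A small change of the eigenvalues, with the same eigenvectors, makes them all distinct. This gives \eqref{e:Q}.

\textit{The correction}.
Choose \eqref{e:Q} so that $gQ/q_*$ is close to $I$ on $\mathcal C$. For an eigenvalue $x$ of $B_k$ with left eigenvector $u\in\V$, put
\[
w=u\,\big[(x-B_1)\cdots(x-B_{k-1})\big]^{-1}g(x)^{-1}.
\]
Then $wg(x)Q(x)=0$, and $w\in\V\setminus\{0\}$ by Lemma \ref{l:inv} and \eqref{e:ginv}. Apply Lemma \ref{l:merge} to these $nl$ pairs $(x,w)$, with $\delta$ so small that $\Ga'_L/L$ and the zeros of $b$ lie in $Y$.

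By Lemma \ref{l:bal}(b), the set $\Ga=\Ga_L\cup\Ga'_L$ is balanced, its degree exceeds $\rho L$, and $P_\Ga=P_{\Ga_L}P'_L$. Define the monic polynomial $q$ of the same degree by $q^{[L]}=q_L^{[L]}\,b\,q_*$. Then
\[
P_\Ga(Lz)/q(Lz)\to g(z)\widetilde Q(z)/q_*(z)\quad\text{uniformly on }\mathcal C.
\]
The limit can be made as close to $I$ as we wish. Since $W_{[0,L]}\asymp I$, we obtain \eqref{e:good} for $J=[0,L]$ and some large $L$. This proves \eqref{e:claim} and the proposition. \qed

\subsection{Proof of Theorem \ref{t:w}}
We return to the given system.

\textit{Choice of the points}.
Take $\beta$ with $\rho(1-3\beta)>\sigma/\pi$, take $N$ from Proposition \ref{p:good}, and split $\R$ into blocks $[lT,(l+1)T]$ with $T$ large. The interval $[lT,(l+1)T-N]$ contains a compact set of measure at least $(1-3\beta)T$ consisting of left endpoints of $N$-good intervals. Cover this set from left to right, starting each new interval at its first point that is not to the left of the end of the previous interval. We obtain $N$-good intervals in the block with disjoint interiors and total degree at least $\sigma T/\pi+1$.

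We keep some blocks and discard the others, balancing the counting function as in the scalar case \cite{Seip,BBK}. Let $\nu$ count the zeros of the scalar polynomials in the kept blocks, with $\nu(0)=0$, and put $h(x)=\nu(x)-\sigma x/\pi$. On each block $h$ varies by at most a constant $C_1$. It gains at least $1$ over a kept block and loses $\sigma T/\pi$ over a discarded one.

For $l=0,1,\dots$, put $a_l=-3C_1$ if $\int_0^{lT}h\ge0$ and $a_l=3C_1$ otherwise, and keep the $l$-th block exactly when $h(lT)<a_l$. Then $h$ is bounded. If $a_l$ stays constant, then after a bounded number of blocks $h$ has the sign of $a_l$, and retains it until $a_l$ changes. Hence $\int_0^xh$ is bounded too. We treat the negative half-line symmetrically.

Let $J_k$ be the intervals in the kept blocks, with sets $\Ga_k$ and polynomials $q_k$ of degrees $m_k$. Let $q$ be the function from Lemma \ref{l:sine} whose zeros are those of all the $q_k$. Then $|q/q_k|\asymp1$ on $\Delta_{J_k}$ and $|q|\asymp1$ on $\partial\Delta_{J_k}$. We will show that $\bigcup\Ga_k$ is complete interpolating.

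\textit{Partial fractions}.
Let $\mathcal R$ be the Hilbert space of sequences $r=(r_k)$, where $r_k=p_k/q_k$ and $p_k$ is a vector polynomial of degree less than $m_k$, with $\|r\|^2=\sum\|r_k\|_{J_k}^2$. Denote by $\Pi_-$ the orthogonal projection in $L^2(\partial\Delta_{J_k})$ onto the functions that are holomorphic outside the disc and vanish at infinity. For $F\in PW_\sigma(W)$ put $r_k=\Pi_-(F/q)$.

By \eqref{e:PP}, the map $F\mapsto r$ is bounded. If $r=0$, then $F/q$ is entire, of exponential type, and of polynomial growth for $|\Im z|\ge1$. So it is a polynomial. Its restriction to $\R+i$ lies in $L^2(W)$, whence $F=0$. If $r$ has finitely many nonzero terms, then it is the image of $F=q\sum r_k$, and $\|F\|\lesssim\|r\|$ by \eqref{e:CN} and by \eqref{e:PP} applied to $F(\cdot+iN)$. Thus $F\mapsto r$ is an isomorphism onto $\mathcal R$.

\textit{Invertibility}.
Put $\varphi_k=\sum_{j\ne k}r_j$; this function is holomorphic on $\Delta_{J_k}$. Since $\Ga_k$ is balanced, there is a unique $s_k=p/q_k$, $\deg p<m_k$, such that $\Ga_k$ annihilates $q_k(\varphi_k-s_k)$. Put $g=P_{\Ga_k}/q_k$. By Lemma \ref{l:bal}(a), $g^{-1}(\varphi_k-s_k)$ is holomorphic on the disc, while $g^{-1}s_k=P_{\Ga_k}^{-1}p$ is holomorphic outside it and vanishes at infinity. Therefore
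\[
s_k=g\,\Pi_-\big((g^{-1}-I)\varphi_k\big),
\]
and \eqref{e:good} gives $\|s_k\|_{J_k}\le3\eta\|\varphi_k\|_{J_k}$. By \eqref{e:C0}, the operator $\mathcal S:r\mapsto(s_k)$ has norm at most $3\eta C_0<1$ in $\mathcal R$. It is essential here that $C_0$ does not depend on $N$.

For $\ga\in\Ga_k$ we have
\[
v_\ga F(\ga)=(q/q_k)(\ga)\,v_\ga\tilde p_k(\ga),\qquad\text{where }(\tilde p_k/q_k)=(I+\mathcal S)r.
\]
This holds for finite sequences $r$, and so for all $r$ by continuity. The map from $(\tilde p_k/q_k)$ to these numbers is block diagonal with square blocks. It is bounded, and by \eqref{e:Ngood} it has a bounded inverse. Hence $F\mapsto(v_\ga F(\ga))$ is a composition of three isomorphisms. \qed

\section{Riesz bases on several intervals}

\subsection{The generating matrix}
Generating functions from $PW_E+zPW_E$, and the matrix of their components in the separate bands, were used by Baranov, Belov and Kuznetsov \cite{BBK} and by Belov and Mironov \cite{BM}. We use this matrix to divide out a complete interpolating system.

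\begin{lem}\label{l:gen}
Let $(\Ga,v)$ be complete interpolating for $PW_\tau$, where some $\tau_j$ may be zero. Then there are an entire $n\times n$ matrix function $M$ and an admissible weight $W$ such that $|M(x)u|\lesssim|u|_x$ on $\R$ and, for every $\sigma>0$, the map $G\mapsto MG$ is an isomorphism of $PW_\sigma(W)$ onto the subspace of $PW_{\tau+\sigma}$ annihilated by $\Ga$.
\end{lem}

\begin{proof}
Let $\mathcal N$ be the space of functions in $\C^n+zPW_\tau$ that are annihilated by $\Ga$. If $\Phi\in\mathcal N$ vanishes at a point $w\notin\Ga$, then $\Phi/(z-w)$ belongs to $PW_\tau$ and is annihilated by $\Ga$. So $\Phi=0$.

Let $\ell_\ga\in PW_\tau$ satisfy $v_{\ga'}\ell_\ga(\ga')=\delta_{\ga\ga'}$. Put $D(z)=\diag(e^{i\tau_jz})$ and
\[
K(z,w)=D(z)\sum_{\ga\in\Ga}\frac{\ell_\ga(z)\,v_\ga D(\ga)^{-1}}{w-\ga}.
\]
For $w\notin\Ga$, the matrix $D(z)^{-1}(I+(z-w)K(z,w))$ has columns in $\mathcal N$ and equals $D(w)^{-1}$ at $z=w$. Thus $\dim\mathcal N=n$. Let the columns of $M$ be a basis of $\mathcal N$, and put $\widetilde M=DM$. Then $M$ is invertible off $\Ga$, and
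\begin{equation}\label{e:MM}
\widetilde M(z)\widetilde M(w)^{-1}=I+(z-w)K(z,w).
\end{equation}
For $|\Im z|\le1$ we have $\sum|\ell_\ga(z)|^2\lesssim1$. Hence $K(z,w)$ is bounded for such $z$ when $w$ stays at a fixed positive distance from $\Ga$.

Put $W(x)=\widetilde M(x+i)^*\widetilde M(x+i)$. Formula \eqref{e:MM} gives $|M(x)u|\lesssim|u|_x$ and $W(x)\le(1+C|x-y|)^2W(y)$. The integral operator with kernel $K(x+i,t+i)$ is bounded in $L^2(\R)$. Indeed, the Cauchy integrals $\int f(t)(t+i-\ga)^{-1}dt$ form an $\ell^2$ sequence, and $(\ell_\ga)$ is a Riesz basis in $PW_\tau$. Dividing \eqref{e:MM} by $z-w$, we conclude that $H$ is bounded in $L^2(W)$. So $W$ is admissible.

The $j$-th row of $M$ has type at most $\tau_j$, so $G\mapsto MG$ is a bounded injection into the required subspace. Conversely, let $F$ lie in that subspace, and put $G=M^{-1}F$. By \eqref{e:MM} with $z=i$, the poles of $M^{-1}$ are simple, and the residue at $\ga$ is a column times $v_\ga$. So $G$ is entire. The same formula, and its analogue with $D^{-1}$ in place of $D$, show that $\|M(w)^{-1}D(w)^{\mp1}\|\lesssim1+|w|$ outside small discs around $\Ga$. Also $|D(w)^{\pm1}F(w)|\lesssim e^{\sigma|\Im w|}$ for $\pm\Im w\ge0$. By the maximum principle, $G$ has type at most $\sigma$. Finally, $|G(x+i)|_x=|(DF)(x+i)|$, and \eqref{e:PP} gives $\|G\|\lesssim\|F\|$.
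\end{proof}

\subsection{Proof of Theorem \ref{t:vec}}
Assume that $\tau_1\ge\dots\ge\tau_n$, and put $\tau_{n+1}=0$. We construct sets $\Ga_k\subset\La$ which, with the rows truncated to their first $k$ entries, are complete interpolating for the types $(\tau_j-\tau_{k+1})_{j\le k}$. We start with $\Ga_0=\varnothing$, and $\Ga_n$ is the required set.

Let $\Ga_{k-1}$ be given, and truncate the rows to $k$ entries. Then $\Ga_{k-1}$ is complete interpolating for $PW_{\tau'}$, where $\tau'=(\tau_j-\tau_k)_{j\le k}$, because the last component of this space is trivial. Put $\sigma=\tau_k-\tau_{k+1}$. If $\sigma=0$, take $\Ga_k=\Ga_{k-1}$.

Otherwise, let $M$ and $W$ be given by Lemma \ref{l:gen}. The set $\La$ is sampling for $PW_{\tau'+\sigma+\e}$, which is a subspace of $PW_{\tau+\e}$. Hence $\La\setminus\Ga_{k-1}$ with the rows $v_\la M(\la)$ is sampling for $PW_{\sigma+\e}(W)$. By Theorem \ref{t:w}, it contains a complete interpolating set $\Ga'$ for $PW_\sigma(W)$. Put $\Ga_k=\Ga_{k-1}\cup\Ga'$. Any data on $\Ga_{k-1}$ can be interpolated in $PW_{\tau'}$, and by Lemma \ref{l:gen} there is exactly one correction $MG$ that gives prescribed values on $\Ga'$. So $\Ga_k$ is complete interpolating for $PW_{\tau'+\sigma}$. \qed

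\subsection{Proof of Theorem \ref{t:ext}}
Decrease $\e$ so that the enlarged intervals are disjoint. By the upper frame bound, the number of points of $\La$ in a unit interval is bounded. If $\La'$ is a maximal $\delta$-separated subset of $\La$, then the Plancherel--P\'olya inequality for $f'$ gives
\[
\sum_{\la\in\La}|f(\la)|^2\lesssim\sum_{\la\in\La'}|f(\la)|^2+\delta^2\|f\|^2
\]
for $f$ with spectrum in $E+[-\e,\e]$, uniformly in $\delta<1$. So for small $\delta$ the set $\La'$ with the rows \eqref{e:rows} is sampling for $PW_{\tau+\e}$. It remains to apply Theorem \ref{t:vec}. \qed

\subsection{Proof of Theorem \ref{t:com}}
We include $\La$ in a complete interpolating sequence for a long interval, and then remove a set that accounts for the complement of $E$. For subsets of $\Z$ this duality is well known, see \cite{CL}. For two intervals a related passage from $E$ to the gap appears in \cite{BM}.

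We may assume that the convex hull of $E$ is $[-a,a]$. Let $E_\delta$ be obtained by removing a piece of length $\delta$ from both ends of each component of $E$. Fix a small $\e>0$ with $K\subset E_\e$. Then $\E(\La)$ is a Riesz sequence in $L^2(E_\e)$, and $\La$ is separated.

\textit{An auxiliary sequence}.
Choose $d>0$ less than a tenth of the separation constant of $\La$, and such that $\sigma=\pi/d>2a$. For each $\la\in\La$, move the nearest point $t$ of $d\Z$ to $\la$, and move $t+3d$ by the opposite amount. The resulting set $Z\supset\La$ is separated and satisfies the assumptions of Lemma \ref{l:sine}. Let $q$ be the corresponding sine-type function; then $|q'|\asymp1$ on $Z$. By the Levin--Golovin theorem \cite[Lectures 22--23]{Levin}, $Z$ is complete interpolating for $PW_\sigma$, and
\begin{equation}\label{e:lag}
\frac{F(z)}{q(z)}=\sum_{\la\in Z}\frac{F(\la)}{q'(\la)(z-\la)},\qquad F\in PW_\sigma.
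\end{equation}

For $c\in\ell^2(Z)$ put $\hat c(t)=\sum c_\la e^{-i\la t}$. We can write $c_\la=F(\la)/q'(\la)$ with a unique $F\in PW_\sigma$. For $\Im z>0$ the right-hand side of \eqref{e:lag} equals $-i\int_0^\infty\hat c(t)e^{izt}dt$, and there is a similar formula for $\Im z<0$. By the Paley--Wiener theorem,
\begin{equation}\label{e:ker}
\hat c=0\text{ on }(-a,a)\quad\Longleftrightarrow\quad F\in PW_{\sigma-a}.
\end{equation}

Next, take a Schwartz function $\psi$ of type at most $\sigma-2a$ with $\psi(0)=1$. The numbers
\[
w_\la=\int_\R\frac{\psi(x-\la)\,q(x)}{q'(\la)(x-\la)}\,dx,\qquad\la\in Z,
\]
are bounded. Let $\varphi$ be a Schwartz function of type at most $2a$. Applying \eqref{e:lag} to $\varphi(z)\psi(x-z)$ at $z=x$ and integrating, we get $\sum w_\la\varphi(\la)=\int\varphi$. By density, $\sum w_\la f(\la)\overline{g(\la)}=\int f\bar g$ for all $f,g\in PW_a$. In other words, if $c_\la=w_\la f(\la)$, then $\hat c$ coincides on $(-a,a)$ with the Fourier transform of $f$.

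\textit{The dual system}.
Let $(b_j-\tau_j,b_j+\tau_j)$, $1\le j<n$, be the gaps of $E$. Put $\tau_n=\sigma-a$ and
\[
u_\la=\big(w_\la e^{ib_1\la},\dots,w_\la e^{ib_{n-1}\la},\,1/q'(\la)\big),\qquad\la\in Z.
\]
For $\delta\in\{0,\e\}$, the map $F\mapsto(u_\la F(\la))$ is an isomorphism of $PW_{\tau+\delta}$ onto
\[
\mathcal K_\delta=\{c\in\ell^2(Z):\ \hat c=0\text{ on }E_\delta\}.
\]
Indeed, the components $F_1,\dots,F_{n-1}$ are determined by the restrictions of $\hat c$ to the gaps of $E_\delta$. After their contribution is subtracted, \eqref{e:ker} with $a-\delta$ in place of $a$ determines $F_n$.

If $c\in\mathcal K_\e$, then the parts of $\hat c$ that correspond to $\La$ and to $Z\setminus\La$ cancel on $E_\e$. Since $\E(\La)$ is a Riesz sequence there, $\|c|_\La\|\lesssim\|c|_{Z\setminus\La}\|$. This means that $(Z\setminus\La,u)$ is sampling for $PW_{\tau+\e}$. By Theorem \ref{t:vec}, there is $T\subset Z\setminus\La$ such that restriction to $T$ maps $\mathcal K_0$ isomorphically onto $\ell^2(T)$.

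Put $\Ga=Z\setminus T\supset\La$. Then $\ell^2(Z)$ is the direct sum of $\ell^2(\Ga)$ and $\mathcal K_0$. The map $c\mapsto\hat c|_E$ takes $\ell^2(Z)$ onto $L^2(E)$ and has kernel $\mathcal K_0$. So its restriction to $\ell^2(\Ga)$ is an isomorphism. Taking complex conjugates, we see that $\E(\Ga)$ is a Riesz basis in $L^2(E)$. \qed

\section{Examples}

\subsection{Dense sets and quasicrystals}
Let $D^-(\La)$ denote the lower uniform density of a separated set $\La$. By Beurling's sampling theorem (see \cite{OU}), $\E(\La)$ is a frame on every interval of length less than $2\pi D^-(\La)$. By Theorem \ref{t:ext}, it contains a Riesz basis for every $E$ of diameter less than $2\pi D^-(\La)$. No arithmetic assumption on $\La$ or $E$ is needed.

For special sets the diameter can be replaced by the measure. Matei and Meyer \cite{MM} proved that a simple quasicrystal $\La$ of density $d$ gives a frame on every compact set of measure less than $2\pi d$, and a Riesz sequence on every finite union of intervals of measure greater than $2\pi d$. Hence $\E(\La)$ contains a Riesz basis in $L^2(E)$ whenever $|E|<2\pi d$, and is contained in one whenever $|E|>2\pi d$.

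\subsection{A dense frame that contains no basis}

\begin{prop}\label{p:ex}
For every sufficiently large integer $N$ there is a separated set $\La$ with $D^-(\La)\ge N$ such that, on $E=[-\pi,\pi]+\{0,2\pi N\}$, the system $\E(\La)$ is a frame that contains no Riesz basis.
\end{prop}

\begin{proof}
Seip \cite{Seip} showed that the points $k(1-|k|^{-1/2})$, $|k|>1$, give a frame in $L^2(-\pi,\pi)$. Round them to the nearest points of $N^{-1}\Z$. For large $N$ the resulting set $\La_1$ still gives a frame. Far from the origin its gaps equal $1$ or $1-1/N$, and the distances between the short gaps tend to infinity.

We check that no $\Ga\subset\La_1$ gives a Riesz basis in $L^2(-\pi,\pi)$. If $\La_1\setminus\Ga$ is finite, then $\#(\Ga\cap[-r,r])=2r+2\sqrt r+O(1)$. By Jensen's formula no nonzero function in $PW_\pi$ vanishes at all but one of the points of $\Ga$, so $\E(\Ga)$ is not minimal. If $\La_1\setminus\Ga$ is infinite, translate the omitted points to the origin and pass to a weak limit. The limit of $\La_1$ has at most one short gap, so it gives a Riesz basis by Kadec's $1/4$ theorem. The limit of $\Ga$ is a proper subset of it, and so gives an incomplete system. Since weak limits of translates preserve the frame property, $\E(\Ga)$ is not a frame.

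Now put $\La_2=N^{-1}(\Z+\frac12)$ and $\La=\La_1\cup\La_2$. A function with spectrum in $E$ has the form $F_1+e^{2\pi iNz}F_2$, where $F_1,F_2\in PW_\pi$. It equals $F_1+F_2$ on $\La_1$ and $F_1-F_2$ on $\La_2$. Hence $\E(\La)$ is a frame in $L^2(E)$. Since $F_1+F_2$ and $F_1-F_2$ range over $PW_\pi$ independently, a Riesz basis $\E(\Ga)$ in $L^2(E)$ with $\Ga\subset\La$ would give a Riesz basis $\E(\Ga\cap\La_1)$ in $L^2(-\pi,\pi)$. We have seen that this is impossible.
\end{proof}

\end{document}
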